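\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Oi}{O(\la^{-\infty})}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Knotted Beltrami fields for generic metrics]{Knotted vortex lines and tubes in Beltrami fields for generic Riemannian metrics}
\author{Claude}
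\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed oriented 3-manifold. For a $C^\infty$-generic metric on $M$ with an elliptic closed geodesic, we show that every link in $M$ is a $C^\infty$ limit of closed vortex lines of Beltrami fields, each of which is the core of structurally stable vortex tubes. The link need not lie in a ball, and no symmetry or spectral multiplicity is used. These metrics are $C^{1,\alpha}$-dense among all metrics. In negative curvature, where there are no elliptic geodesics, we realize any link contained in a ball after a $C^2$-small change of the metric.
\end{abstract}
\maketitle

\section{Introduction}

A steady flow of an ideal fluid on a closed, connected, oriented Riemannian 3-manifold $(M,g)$ is a vector field with $\nabla_uu=-\nabla P$ and $\Div u=0$. Among these flows are the \emph{Beltrami fields},
\[
\curl u=\la u\,,
\]
where $\la$ is a nonzero constant, which we take to be positive. Their trajectories are both stream lines and \emph{vortex lines}, and a solid torus with invariant boundary is a \emph{vortex tube}. The search for knotted vortex tubes goes back to Kelvin. Arnold~\cite{Ar} identified Beltrami fields as the steady flows in which arbitrarily complicated trajectories should be expected.

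In $\RR^3$, Enciso and Peralta-Salas~\cite{EP1,EP2} proved that any link can be slightly deformed into closed vortex lines, or thin vortex tubes, of a Beltrami field. They use a Runge-type theorem, which fails on a closed manifold because the eigenspaces of curl are finite-dimensional. On the 3-sphere, Etnyre and Ghrist~\cite{EG} obtained knotted Beltrami fields by building the metric from the flow.

For a given metric, the basic result is that of Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT}. They showed that on the round sphere, the standard flat torus and lens spaces, every link contained in a ball is realized up to diffeomorphism. A probabilistic version on the torus appears in~\cite{EPR}. These results depend on the unbounded multiplicity of the spectrum, whereas for a generic metric all eigenvalues are simple~\cite{EP3}. Moreover, the link is shrunk to size $1/\la$. To our knowledge nothing of this kind was known for generic metrics.

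Our goal is to obtain the Euclidean conclusion, with the link in a prescribed position, for generic metrics on an arbitrary closed 3-manifold. Some genericity is necessary, because on most flat tori all vortex lines of Beltrami fields are straight (Section~\ref{S.final}).

Call a closed geodesic \emph{elliptic} if its linearized Poincar\'e map has four distinct eigenvalues of modulus one. Let $\cE$ be the open set of smooth metrics on $M$ with such a geodesic, endowed with the $C^\infty$ topology. Call a closed vortex line a \emph{twist line} if its multipliers lie on the unit circle, are not roots of unity of order at most~4, and its first Birkhoff coefficient is nonzero. By Moser's theorem~\cite{SM}, a twist line is the core of a nested family of arbitrarily thin vortex tubes. It persists under $C^4$-small smooth volume-preserving perturbations of the field.

\begin{theorem}\label{T.main}
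There is a residual set $\cR\subset\cE$ such that the following holds for every $g\in\cR$. Given a link $L\subset M$, an integer $m$ and $\ep>0$, there are Beltrami fields $u$ with arbitrarily large eigenvalue, and diffeomorphisms $\Phi$ of $M$ that are $\ep$-close to the identity in $C^m$, such that every component of $\Phi(L)$ is a twist line of~$u$.

In particular, any finite union of disjoint closed curves and solid tori in $M$ is isotopic to a structurally stable union of vortex lines and vortex tubes of a Beltrami field.
\end{theorem}

On every $M$, the set $\cE$, and hence $\cR$, is $C^{1,\alpha}$-dense in the space of all metrics for each $\alpha<1$. On the 3-sphere, a generic metric with sectional curvatures in $(\frac9{16},1)$ belongs to $\cR$. Both facts are proved in Section~\ref{S.final}.

The proof also gives the inverse localization property of~\cite{EPT}. Let $v$ solve $\curl v=v$ in $\RR^3$, and fix $R,m,\ep$. We say that a Beltrami field $u$ with eigenvalue $\la$ \emph{reproduces $v$ at} $p\in M$ if, in some oriented normal coordinates centered at $p$,
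\[
\|u(\cdot/\la)-v\|_{C^m(B_R)}<\ep\,.
\]

\begin{theorem}\label{T.local}
One can choose $\cR$ so that, for all $g\in\cR$, all $v,R,m,\ep$ and every nonempty open set $U\subset M$, there are Beltrami fields with arbitrarily large eigenvalue that reproduce $v$ at a point of~$U$.
\end{theorem}

For instance, the Euclidean horseshoes of~\cite{EPR} then give Beltrami fields with positive topological entropy for every $g\in\cR$.

We do not know whether the elliptic geodesic can be dispensed with in the $C^\infty$ topology. In negative curvature we prove a weaker result by a different method.

\begin{theorem}\label{T.neg}
Let $g$ be a real-analytic metric of negative sectional curvature, and fix $v,R,m,\ep$. For every large enough eigenvalue $\la$ of $g$, there is a smooth metric $g'$ with $\|g'-g\|_{C^2}<\ep$ and a Beltrami field of $g'$, with eigenvalue $\la$, that reproduces $v$ at some point.
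\end{theorem}

Analytic metrics are dense, so we can combine this with the Euclidean realization theorem in the form of~\cite[Theorem 2.2]{EPT}. It follows that the metrics realizing a given link type in a ball, by structurally stable vortex lines and tubes, are $C^2$-dense among negatively curved metrics.

Theorem~\ref{T.main} rests on a substitute for the Runge theorem. An elliptic geodesic carries an approximate Beltrami field that is negligible away from the geodesic. Wherever a field does not vanish, a small source term can be absorbed into the metric. So this field can emit and reabsorb much weaker beams, which in turn can feed still weaker ones. Three generations of beams reach every point off the link while leaving the link untouched. The last generation absorbs the error made by cutting off a local solution near the link.

Several ingredients come from earlier work. Quasimodes on elliptic geodesics are due to Babich, Lazutkin and Ralston~\cite{Ra}. Moving eigenvalues with a monotone perturbation is an idea of Hassell~\cite{Ha}, applied to quasimodes by Colin de Verdi\`ere~\cite{CdV} and by Gomes and Hassell~\cite{GH}. Adapting the metric to a field underlies~\cite{EG}; see~\cite{CK} for fields with zeros and~\cite{ADLT} for Laplace eigenfunctions.

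In Section~\ref{S.main} we deduce Theorems~\ref{T.main} and~\ref{T.local} from an approximation theorem. This theorem is proved in Section~\ref{S.approx}, using auxiliary results established in Sections~\ref{S.beams}--\ref{S.feed}. Theorem~\ref{T.neg} is proved in Section~\ref{S.neg}, and Section~\ref{S.final} contains some concluding remarks.

\section{Proof of the main theorem}\label{S.main}

We write $\|\cdot\|$ for the $L^2$ norm. For fields, $\Oi$ means smaller than any power of $\la$ in every $C^l$ norm.

Given a positive symmetric endomorphism $S$ of $TM$, let $g_S:=g(\det(S)S^{-1}\cdot,\cdot)$. Its Hodge star on 1-forms is $*_g\circ S$. Hence $\curl u=\la Su$ holds if and only if $Su/\det S$ is a Beltrami field of $g_S$ with eigenvalue $\la$. Sources will be absorbed by means of the symmetric tensor
\begin{equation}\label{H}
H(F,w):=\frac{F\otimes w+w\otimes F}{|w|^2}-\frac{(F\cdot w)\,w\otimes w}{|w|^4}\,,\qquad H(F,w)\,w=F\,.
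\end{equation}

For a unit vector $\om$, put $e_\om:=e_1+ie_2$, where $(e_1,e_2,\om)$ is an oriented orthonormal basis. Then $i\om\times e_\om=e_\om$.

Let $(s,z)$ be Fermi coordinates along an embedded geodesic. A \emph{Gaussian beam} with frequency $\la$ and potential $V$ is a complex field $ae^{i\kappa\phi}$, defined on a thin tube independent of $\la$, with the following properties:
\begin{itemize}
\item $\phi=s+\frac12Q(s)z\cdot z+O(|z|^3)$, with $\Im Q>0$;
\item $a\sim\sum_{j\geq0}\kappa^{-j}a_j$, and on the geodesic $a_0$ is a nonzero multiple of $e_{\partial_s}$;
\item for all $l$ and $N$,
\begin{equation}\label{beam}
|\nabla^l(\curl-\la-V)(ae^{i\kappa\phi})|\leq C_{l,N}\,\la^{l+1}(|z|+\la^{-1})^Ne^{-\kappa\Im\phi}\,.
\end{equation}
\end{itemize}
By the form of $a_0$, the real part of a beam has modulus comparable to $e^{-\kappa\Im\phi}$. We extend beams by a fixed cutoff in $|z|$, which introduces an error $\Oi$.

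An elliptic geodesic with multipliers $e^{\pm i\theta_1},e^{\pm i\theta_2}$ is \emph{nonresonant} if $\theta_1,\theta_2,\pi$ are rationally independent.

\begin{lemma}\label{L.beams}
(i) An embedded geodesic segment carries beams with $\kappa=\la$, for all large $\la$ and any smooth $V$. They can be normalized by $Q=iI$ and $a_0=e_{\partial_s}$ at $s=0$, and they depend smoothly on the segment and on~$V$.

(ii) A simple nonresonant elliptic geodesic of length $\ell$ carries beams with $V=0$, $\kappa=2\pi n/\ell$ and real frequencies $\la_n=2\pi n/\ell+\mu_0+O(n^{-1})$.
\end{lemma}

An \emph{approximate Beltrami field near} a compact set $K$ is a family $b=b_\la$ of real fields on a fixed neighborhood of $K$ such that $(\curl-\la)b=\Oi$ and $\|b\|_{C^l}\leq C_l\la^{A+l}$ for some $A$ and all~$l$.

\begin{theorem}\label{T.approx}
There is a dense set $\cD\subset\cE$ with the following property. Each $g\in\cD$ has a simple nonresonant elliptic geodesic $\gamma$, with frequencies $\la_n$, and a geodesic segment $c$ such that the following holds.

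Let $K\subset M\setminus(\gamma\cup c)$ be a point or a link with no geodesic component, and let $b$ be an approximate Beltrami field near $K$. There is a neighborhood $W_0$ of $K$ such that, for any $k\geq5$ and $\la=\la_n$ large, there is a smooth metric $g'$, equal to $g$ on $W_0$, and a Beltrami field $u$ of $g'$ with a simple eigenvalue $\la'$, satisfying
\[
\|g'-g\|_{C^k}+|\la'-\la|+\|u-b\|_{C^k(W_0)}\leq\la^{-k}\,.
\]
\end{theorem}

We will apply it to the following local solution.

\begin{lemma}\label{L.link}
Let $K$ be a link with unit tangent $T$. There is an approximate Beltrami field near $K$ such that, along $K$ and for unit normal vectors $Y$,
\[
b=T+\Oi\,,\qquad (\nabla_Yb)^\perp=\tfrac\la2\,T\times Y+\Oi\,.
\]
\end{lemma}

\begin{proof}
For $y\in K$ and a unit normal $\om$ at $y$, let $b_{y,\om}$ be the normalized beam along a short geodesic through $y$ with direction $\om$, where $e_\om=T+i\om\times T$. Set
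\[
b:=\Re\ \la^{1/2}\iint f(y,\om)\,b_{y,\om}\,dy\,d\om\,,\qquad f\sim\sum_{j\geq0}\la^{-j}f^{(j)}\,.
\]
This is an approximate Beltrami field near $K$. At a point $y'\in K$, the phase is $O(|y-y'|^2)$ and its imaginary part is at least $c|y-y'|^2$. By stationary phase~\cite[Theorem 7.7.5]{Ho}, $b$ and $\la^{-1}\nabla b$ have expansions along $K$ in powers of $\la^{-1}$. The coefficients of $\la^{-j}$ are
\[
\Re\int\varrho f^{(j)}e_\om\,d\om\qquad\text{and}\qquad\Re\int i\varrho f^{(j)}\,\om\otimes e_\om\,d\om\,,
\]
plus terms determined by $f^{(0)},\dots,f^{(j-1)}$. Here $\varrho(y',\om)$ is smooth and nowhere zero.

Take $\varrho f^{(j)}=f_0-if_1+f_2$, where $f_r$ is a real harmonic of degree $r$ on the normal circle. The first integral is $2\pi f_0T+\int f_1\,\om\times T\,d\om$, which is arbitrary. The traceless symmetric part of the normal block of the second is $-\int f_2\,\om\otimes(\om\times T)\,d\om$, which is also arbitrary. We can therefore arrange recursively that $b=T+\Oi$ on $K$, and that the traceless symmetric part of the normal block of $\nabla b$ is $\Oi$. Its trace is then $\Oi$, because so are $\Div b$ and $T\cdot\nabla_Tb$. Its antisymmetric part is determined by $T\cdot\curl b=\la+\Oi$.
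\end{proof}

We now prove Theorem~\ref{T.main}. Fix $L,m,\ep$ and $\Lambda>0$. Let $\mathcal O$ consist of the metrics in $\cE$ with a simple eigenvalue larger than $\Lambda$ whose eigenfield has a link of twist lines at $C^m$ distance less than $\ep$ from $L$. This set is open, since simple eigenfields depend continuously on the metric. We claim that its closure contains $\cD$.

Let $g\in\cD$. Move $L$ slightly to a link $K$ that avoids $\gamma\cup c$, has no geodesic component, and whose components have lengths $\ell_i$ with $\ell_i/\ell$ irrational. Let $\vartheta_i$ be their normal holonomy angles. Each sequence $\la_n\ell_i/2+\vartheta_i$ is equidistributed modulo $\pi$. Hence, along a subsequence, all these angles stay a fixed distance away from $\pi\ZZ$.

Apply Theorem~\ref{T.approx} to the field of Lemma~\ref{L.link}, with $k$ large. Use normal coordinates $(s,z)$ around $K$ given by a parallel normal frame. For $|z|\leq\la^{-4}$, the vortex lines of $u$ solve
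\[
\frac{dz}{ds}=\frac\la2\,T\times z+G(s,z)\,,\qquad |G(s,0)|\leq C\la^{-k}\,,\quad|\partial_zG|\leq C\la^{-1}\,.
\]
The linear part generates rotations. By Gronwall's inequality, the return map moves the origin by $O(\la^{-k})$, and its derivative is $O(\la^{-1})$-close to the rotation of angle $\la\ell_i/2+\vartheta_i$. So it has a fixed point with $|z|\leq C\la^{-k}$. As the return map preserves an area form, the multipliers are non-real and lie on the unit circle. Differentiating the equation shows that this periodic orbit is $O(\la^{C(m)-k})$-close to $K$ in $C^m$.

It remains to create twist. Let $\alpha$ be the 1-form dual to $u$. In a flow box on the orbit with $d\alpha=dx\wedge dy$, replace $\alpha$ by $\alpha+\psi(t,x,y)\,dt$. This composes the return map of $\ker d\alpha$ with a Hamiltonian map. An arbitrarily small, compactly supported $\psi$ therefore turns the orbit into a twist line. The $g'$-dual field $u'$ of the new form satisfies $\curl u'-\la'u'=F$, where $F$ is small and supported where $u'\neq0$. Thus $\curl u'=\la'Su'$ with $S=I+H(F,u')/\la'$. The resulting metric is as close to $g'$ as we wish, and the eigenvalue stays simple. This proves the claim.

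The space of links is separable in each $C^m$ topology. Let $\cR$ be the intersection of countably many of the open dense sets $\mathcal O$. Theorem~\ref{T.main} follows by isotopy extension. For its last assertion, apply the first one to the curves and the cores of the solid tori.

Theorem~\ref{T.local} is proved in the same way. By~\cite[Section 7]{EPT}, $v$ can be approximated in $C^m(B_R)$ by a finite sum $\Re\sum c_je_{\om_j}e^{i\om_j\cdot x}$. Take $p\in U\setminus(\gamma\cup c)$, and let $b:=\Re\sum c_jb_{\om_j}$, where $b_{\om_j}$ is the normalized beam through $p$ with direction $\om_j$. In normal coordinates, $b(\cdot/\la)$ converges to that sum. Theorem~\ref{T.approx} with $K=\{p\}$ then shows that the metrics with a simple eigenvalue larger than $\Lambda$, whose eigenfield reproduces $v$ at a point of $U$, are dense in $\cE$. They also form an open set, and countably many choices of the data suffice.

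\section{Proof of Theorem~\ref{T.approx}}\label{S.approx}

The proof has three steps. We first find a network of geodesic segments that leads from $\gamma$ to the region where $b$ is cut off. We then perturb the metric so that at most one eigenvalue lies near $\la$. Finally we place beams on the network.

\subsubsection*{Step 1: A network of geodesics}
A family of segments \emph{covers} a set if every point of the set lies on one of the segments, at an arc length from its ends that is uniformly bounded below.

\begin{proposition}\label{P.net}
For a dense set $\cD\subset\cE$ there are a simple nonresonant elliptic geodesic $\gamma$ and a geodesic segment $c$ with the following property. Let $K\subset M\setminus(\gamma\cup c)$ be a point or a link, let $x_*\in\gamma\setminus c$, and let $Z\subset M\setminus(K\cup\{x_*\})$ be compact. Then there are compact families $\cF_1,\cF_2,\cF_3$ of embedded geodesic segments, disjoint from $K\cup\{x_*\}$, such that:
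\begin{itemize}
\item the ends of the segments of $\cF_1$ lie on $\gamma$;
\item $\cF_j$ covers the ends of the segments of $\cF_{j+1}$, for $j=1,2$;
\item $\cF_3$ covers $Z$.
\end{itemize}
\end{proposition}

Since $K$ contains no complete geodesic, by compactness neither does a small closed neighborhood $W$ of $K$. We take $W$ disjoint from $\gamma$ and contained in the domain of $b$. Let $\chi_K$ be a cutoff supported in $W$ and equal to 1 near $K$. Fix $x_*$ and apply the proposition with $Z:=\supp\nabla\chi_K$.

\subsubsection*{Step 2: Isolating the frequency}
Let $D$ be a small ball centered at $x_*$ such that $4D$ misses $W$ and all the segments. Let $\mathcal N$ be a closed neighborhood of $W\cup\gamma$, so small that $\mathcal N\setminus D$ contains no complete geodesic. Then every geodesic meets the open set
\[
\Omega:=(M\setminus\mathcal N)\cup D\,.
\]
Fix a smooth function $0\leq\zeta\leq1$ that equals 1 on $\Omega\cup2D$, and vanishes on $W$ and near $\gamma\setminus3D$.

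Let $q$ be the real part of the beam on $\gamma$, with $\la=\la_n$. Put $\rho^2:=\Im Q(s)z\cdot z$. On the tube $\cT:=\{\rho\leq\la^{-1/3}\}$, the function $|q|^2$ is comparable to $e^{-\kappa\rho^2}$. Let $\chi$ be a cutoff at this scale, supported in $\cT$ and equal to 1 for $\rho\leq\frac12\la^{-1/3}$. Define
\[
B:=\zeta\Big(I-\chi\,\frac{q\otimes q}{|q|^2}\Big)\,.
\]
Then $0\leq B\leq I$, $\|B\|_{C^l}\leq C_l\la^l$ and $Bq=\Oi$. Moreover, $B=\zeta I$ outside $3D$.

\begin{proposition}\label{P.gap}
For large $n$ there is $\tau\in[0,\la^{-2k-1}]$ such that the problem $\curl u=\mu(I+\tau B)u$ has at most one eigenvalue, counted with multiplicity, with $|\mu-\la|\leq\delta:=\la^{-2k-12}$.
\end{proposition}

\subsubsection*{Step 3: Feeding the local solution}

\begin{proposition}\label{P.feed}
There is a neighborhood $W_1$ of $K$ with the following property. For any $P$ and all large $n$, there are a smooth field $w$ and a smooth symmetric tensor $h$, with $w=b$ and $h=0$ on $W_1$, such that $S:=I+\tau B+h$ satisfies
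\[
\|h\|_{C^k}\leq\la^{-2k-14}\,,\qquad\|w\|\geq1\,,\qquad\|\curl w-\la Sw\|\leq\la^{-P}\,.
\]
\end{proposition}

Set $g':=g_S$. Then $\|g'-g\|_{C^k}\leq C\la^{-k-1}$, and $g'=g$ on $W_1$, which we take inside $W$. The operator $S^{-1}\curl$ is self-adjoint for the $L^2$ product with weight $S$. By the min-max principle, adding $h$ moves the eigenvalues near $\la$ by at most $C\la\|h\|_{C^0}\ll\delta$. So at most one eigenvalue lies within $\delta/2$ of $\la$.

For large $P$, the spectral theorem now gives a simple eigenvalue $\la'$ with $|\la'-\la|\leq C\la^{-P}$. The projection $u$ of $w$ onto its eigenspace satisfies $\|u-w\|\leq C\la^{-P}/\delta$. On $W_1$ we have
\[
(\curl-\la')(u-b)=(\la'-\la)b+\Oi\,,
\]
and this equation also determines $\Div(u-b)$. Interior elliptic estimates on a neighborhood $W_0\Subset W_1$ of $K$ give $\|u-b\|_{C^k(W_0)}\leq\la^{C-P}$, with $C$ independent of $P$. Taking $P$ large proves the theorem, with the Beltrami field $Su/\det S$.

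\section{Proof of Lemma~\ref{L.beams}}\label{S.beams}

We adapt the scalar construction of~\cite{Ra}. We work with formal power series in $z$ and $\kappa^{-1}$, and apply Borel's lemma at the end.

The phase must solve $\nabla\phi\cdot\nabla\phi=1$. To second order this holds with $Q=Y'Y^{-1}$, where the columns of $Y$ are complex normal Jacobi fields spanning a positive Lagrangian plane. Then $Y$ is invertible and $\Im Q>0$~\cite{Ra}. In case (ii) we take as columns two Floquet solutions, one from each conjugate pair, so that $Q$ is periodic.

The operator $\mathcal L:=\nabla\phi\cdot\nabla$ does not lower the order of vanishing in $z$. On homogeneous terms it acts, to leading order, as $\partial_s+(Qz)\cdot\partial_z$. This is $\partial_s$ in the variables $(s,Y^{-1}z)$. An equation for $\mathcal L$ can therefore always be solved, degree by degree, on a segment. On $\gamma$ it has a unique periodic solution in every positive degree, by nonresonance. This determines the higher-order terms of $\phi$.

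For the amplitude, write $\la-\kappa\sim\sum\mu_j\kappa^{-j}$, with all $\mu_j=0$ in case (i). We need
\[
(i\nabla\phi\times{}-1)a_0=0\,,\qquad(i\nabla\phi\times{}-1)a_{j+1}=-(\curl-V)a_j+\sum_{l\leq j}\mu_la_{j-l}\,.
\]
The map $i\nabla\phi\times$ has simple eigenvalues $0$ and $\pm1$. Let $e$ and $e^*$ be right and left eigenvectors for the eigenvalue 1, with $e^*(e)=1$. They can be chosen periodic, since complex line bundles over a circle are trivial. The equations determine $a_j$ up to a term $\alpha_je$.

Differentiating the eigenvalue $\sqrt{\xi\cdot\xi}$ of $i\xi\times$ gives $e^*(\xi\times e)=-i\nabla\phi\cdot\xi$. With $\beta:=e^*(\curl e)-V$, the solvability conditions thus read
\[
(-i\mathcal L+\beta-\mu_0)\alpha_0=0\,,\qquad(-i\mathcal L+\beta-\mu_0)\alpha_j=\mu_j\alpha_0+\text{known terms}\quad(j\geq1)\,.
\]
On a segment they can be solved, smoothly in all parameters. On $\gamma$, let $\mu_0$ be the mean of $\beta|_\gamma$. Then the first equation has a nowhere vanishing periodic solution in degree zero. Dividing by it reduces each positive degree to the problem for $\mathcal L$. For $j\geq1$, the only obstruction is in degree zero, and it is removed by the choice of $\mu_j$. This gives~\eqref{beam}.

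Finally, curl is symmetric and the beam has $L^2$ norm of order $\kappa^{-1/2}$. Hence $\Im\la=O(\kappa^{-\infty})$, and $\la$ can be taken real.

\section{Proof of Proposition~\ref{P.net}}\label{S.net}

We use two standard local perturbations of the metric.

(a) Finitely many interior self-crossings of a geodesic can be removed by a $C^\infty$-small perturbation supported near them~\cite{Rad}. Indeed, in dimension three the strands can be replaced near a crossing by disjoint nearby geodesic arcs. The small geodesic curvature created where they are reconnected is cancelled by a conformal change.

(b) Subtracting $(E(s)z\cdot z)\,ds^2$, cut off in $z$, from the metric preserves a geodesic arc and adds the symmetric matrix $E(s)$ to its Jacobi operator.

Start with $g\in\cE$. By (a), we may assume that its elliptic geodesic $\gamma$ is simple. There is a nonconstant geodesic orthogonal to $\gamma$ at both ends (cf.~\cite{Gr}). Otherwise the energy, which satisfies the Palais--Smale condition on paths with ends on $\gamma$, would deform this path space onto the constant paths. All the groups $\pi_j(M,\gamma)$ would then vanish, contradicting $H_3(M)\neq0$.

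Stop this geodesic at its first return to $\gamma$, and call it $c:[0,\ell_c]\to M$. It is not tangent to $\gamma$ at its ends, and it has finitely many self-crossings. Using (b) with a small nonnegative multiple of the identity, we make its ends nonconjugate. Then $c$ belongs to a two-parameter family of segments whose ends move independently along $\gamma$. The normal variation fields $J_1,J_2$ of this family satisfy
\[
J_1(0)\neq0\,,\quad J_1(\ell_c)=0\,,\qquad J_2(0)=0\,,\quad J_2(\ell_c)\neq0\,.
\]

Let $Y(s)x$ be the normal Jacobi field equal to $x$ at $0$ and to zero at $\ell_c$. By Green's identity, under (b) the first variation of $J_2'(0)$ is $\pm\int Y^{t}EJ_2\,ds$. Concentrate $E$ near a point where $Y$ is invertible and $J_2\neq0$. We can then arrange that $J_2'(0)$ is not parallel to $J_1(0)$. Hence $J_1$ and $J_2$ are independent for small $s>0$, and the segments of the family near $c$ sweep out a set with nonempty interior. Moving one end slightly and using (a), we also make $c$ embedded. All these properties are open in the metric.

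We now impose two residual conditions. The first is that $\gamma$ is nonresonant, which is generic by the Klingenberg--Takens theorem~\cite{KT,An}. The second is that embedded segments are dense among all geodesic segments $t\mapsto\exp(t\xi)$, $0\leq t\leq1$. To see that it is generic, fix an open set of vectors $\xi$. The metrics for which one of these vectors gives an embedded segment form an open set. This set is dense by (a), because a generic metric has only countably many closed geodesics. This defines $\cD$.

Call a segment \emph{admissible} if it is embedded and misses $K\cup\{x_*\}$. Admissible segments form an open dense set, since those meeting a finite union of curves form a closed null set. Let $\cF_1$ be a small compact neighborhood of $c$ in its two-parameter family. It consists of admissible segments and covers a nonempty open set $U_1$. For $j=1,2$, let $U_{j+1}$ be the union of the interiors of all admissible segments with both ends in $U_j$. These sets are open.

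The set $U_2$ is dense. Indeed, given a nonempty open set $U$, the unit vectors over $U_1$ whose geodesics pass through $U$ form a nonempty open set. By Poincar\'e recurrence, some of these geodesics later return to $U_1$. So the segments from $U_1$ to $U_1$ through $U$ form a nonempty open set, which contains an admissible segment.

If $x\notin K\cup\{x_*\}$, a generic short segment centered at $x$ has both ends in the open dense set $U_2$. Hence $Z\subset U_3$. By compactness, $Z$ is covered by a compact family $\cF_3$ of admissible segments with ends in $U_2$. In the same way, these ends are covered by a compact family $\cF_2$ with ends in $U_1$.

\section{Proof of Proposition~\ref{P.gap}}\label{S.gap}

The point is that $B$ is quantitatively positive on approximate eigenfields orthogonal to $q$.

\begin{lemma}\label{L.coer}
If $n$ is large and $f$ is a smooth field orthogonal to $q$, then
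\[
\|f\|\leq C\,\Xi\,,\qquad\text{where }\ \Xi:=\la\|Bf\|_{H^1}+\|(\curl-\la)f\|_{H^2}\,.
\]
\end{lemma}

\begin{proof}
Let $\Delta:=\curl^2-\nabla\Div$. Since every geodesic meets $\Omega$, for large $\la$ we have the standard estimate
\[
\|F\|\leq C\big(\|F\|_{L^2(\Omega)}+\la^{-1}\|(\Delta-\la^2)F\|\big)\,.
\]
Otherwise, as $\Delta$ has scalar principal symbol, a sequence violating it would have a nonzero semiclassical measure that is invariant under the geodesic flow and vanishes over $\Omega$; see~\cite[Chapter 5]{Zw}. The factorization $\Delta-\la^2=(\curl+\la+\la^{-1}\nabla\Div)(\curl-\la)$ then gives
\begin{equation}\label{obs}
\|F\|\leq C\big(\|F\|_{L^2(\Omega)}+\|(\curl-\la)F\|_{H^2}\big)\,.
\end{equation}

Let $\cT_0$ be the part of $\cT$ over a fixed arc of $\gamma$, chosen so that $\cT\cap D\subset\cT_0\subset2D$. On $\cT_0$ we have $f-Bf=\psi q$ for a function $\psi$, and $|\psi q|\leq|f|$. Consequently
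\begin{align*}
\nabla\psi\times q&=(\curl-\la)(f-Bf)-\psi(\curl-\la)q\,,\\
\nabla\psi\cdot q&=\Div(f-Bf)-\psi\Div q\,.
\end{align*}
For any field, $\Div F=-\la^{-1}\Div(\curl-\la)F$. By~\eqref{beam}, both $(\curl-\la)q$ and $\Div q$ are bounded on $\cT$ by $\Oi|q|$. Therefore
\[
\big\||q|\,\nabla\psi\big\|_{L^2(\cT_0)}\leq C\,\Xi+\Oi\|f\|\,.
\]

In the variables $(s,(\Im Q)^{1/2}z)$, the measure $|q|^2dx$ on $\cT_0$ is comparable to the product of Lebesgue measure on an interval and a Gaussian on a disk. Its Poincar\'e constant is thus bounded independently of $\la$. So there is a constant $c_0$, with $|c_0|\leq C\la^{1/2}\|f\|$, such that $\|f-c_0q\|_{L^2(\cT_0)}\leq C\,\Xi+\Oi\|f\|$.

On $\Omega\setminus\cT_0$ we have $f=Bf$ and $q=\Oi$. Applying~\eqref{obs} to $f-c_0q$, we find
\[
\|f\|\leq\|f-c_0q\|\leq C\,\Xi+\Oi\|f\|\,.\qedhere
\]
\end{proof}

Let $\mu_j(\tau)$ be the positive eigenvalues of $\curl u=\mu(I+\tau B)u$, in increasing order, for $0\leq\tau\leq\la^{-2k-1}$. By analytic perturbation theory they are Lipschitz. For almost every $\tau$ there are eigenfields $u_j$, orthonormal for the weight $I+\tau B$, with
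\[
\mu_j'=-\mu_j\langle Bu_j,u_j\rangle\leq0\,.
\]
By Weyl's law, only $O(\la^3)$ of these eigenvalues ever enter $\mathcal I:=[\la-\delta,\la+\delta]$. For those in $\mathcal I$, elliptic estimates and the equation $\Div u_j=-\tau\Div(Bu_j)$ give $\|u_j\|_{H^l}\leq C\la^l$ for $l\leq2$.

Suppose that two eigenvalues lie in $\mathcal I$. Some normalized combination $f$ of their eigenfields is orthogonal to $q$, and
\[
\|(\curl-\la)f\|_{H^2}\leq C(\delta\la^2+\tau\la^5)=o(1)\,.
\]
Lemma~\ref{L.coer} gives $\|Bf\|_{H^1}\geq c\la^{-1}$. Since $\|Bf\|_{H^2}\leq C\la^2$, interpolation yields $\|Bf\|\geq c\la^{-4}$. Thus $\langle Bf,f\rangle\geq\|Bf\|^2\geq c\la^{-8}$, and one of the two eigenvalues satisfies $\mu_j'\leq-c\la^{-7}$.

By monotonicity, the set of $\tau$ for which a given $\mu_j$ lies in $\mathcal I$ and moves this fast has measure at most $C\delta\la^7$. So the set of $\tau$ with two eigenvalues in $\mathcal I$ has measure at most $C\delta\la^{10}=C\la^{-2k-2}$. This is less than $\la^{-2k-1}$, and the proposition follows.

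\section{Proof of Proposition~\ref{P.feed}}\label{S.feed}

In this section, constants $C$ and $c$ in exponents may depend on $k$, $b$ and the network. They do not depend on $P$ or on the numbers $r_j\geq1$ and $0=N_0<N_1<\dots<N_4$ chosen below.

Choose a $\la^{-1}$-net in each family $\cF_j$. This gives $O(\la^6)$ segments $\sigma_\nu$, and we write $j(\nu)$ for the index of the family. Let $b_\nu$ be the real part of a beam along $\sigma_\nu$ with potential $\la\tau\zeta$. We cut it off in $s$ so that it is unchanged over $\sigma_\nu$ and vanishes at distance $\la^{-1/2}$ beyond the ends. The tubes are taken so thin that they miss $3D$ and a neighborhood of $K$. We add $b_0:=q$ to the list, with $j(0)=0$.

We use cutoffs $\beta$ built from $e^{-1/t}$, which satisfy $|\beta^{(l)}|\leq C_{l,\theta}\,\beta^{1-\theta}$ for every $\theta>0$. Then $|\nabla^lb_\nu|\leq C_{l,\theta}\la^l|b_\nu|^{1-\theta}$. Distinguishing whether or not $|b_\nu|\geq\la^{-1/\theta}$, we get
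\begin{equation}\label{tame}
|\nabla^lb_\nu|\leq C_l\la^{l+1}|b_\nu|+\Oi\,.
\end{equation}

Let $\xi_\nu$ be independent random variables, uniform on $[1,2]$, and define
\[
\tilde w:=\sum_\nu\xi_\nu\la^{-N_{j(\nu)}}b_\nu+\la^{-N_4}\chi_Kb\,,\qquad
\Theta^2:=\sum_\nu\la^{-2N_{j(\nu)}}|b_\nu|^2\,.
\]

Put $\mathcal A:=\curl-\la(I+\tau B)$. Then $\mathcal Aq=\Oi$ and $\mathcal A(\chi_Kb)=\nabla\chi_K\times b+\Oi$. For $\nu\neq0$, we have $Bb_\nu=\zeta b_\nu$, so
\[
|\nabla^l\mathcal Ab_\nu|\leq C_l\la^{l+1}e^{-c\la\dist(\cdot,\partial\sigma_\nu)^2}+\Oi\,.
\]
Truncate this source smoothly to the set $\la\dist(\cdot,\partial\sigma_\nu)^2\leq2r_{j(\nu)}\log\la$, leaving it unchanged where the left side is at most $r_{j(\nu)}\log\la$. Grouping the terms by generation, we obtain
\begin{equation}\label{sources}
\Big\|\mathcal A\tilde w-\sum_{j=1}^4F_j\Big\|\leq\sum_{j=1}^4\la^{C-N_j-cr_j}\,,\qquad\|F_j\|_{C^k}\leq\la^{C-N_j}\,,
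\end{equation}
where $F_4:=\la^{-N_4}\nabla\chi_K\times b$.

Each $F_j$ is supported in a set $Z_j$ that does not depend on the $\xi_\nu$. By Proposition~\ref{P.net}, every point of $Z_j$ lies within $C(r_j\log\la/\la)^{1/2}$ of a geodesic carrying a beam of generation $j-1$, away from the ends of that geodesic. Hence
\begin{equation}\label{floor}
\Theta\geq\la^{-N_{j-1}-Cr_j}\qquad\text{on }Z_j\,.
\end{equation}
We will choose $N_j-N_{j-1}$ to be a large multiple of $1+r_j$. Then the last term of $\tilde w$ is negligible on $Z_j$ compared with $\Theta$. By~\eqref{tame} and~\eqref{floor},
\begin{equation}\label{tame2}
|\nabla^l\tilde w|\leq\la^C\Theta\,,\qquad|\nabla^l\Theta^2|\leq\la^C\Theta^2\qquad\text{on }Z_j\,,\quad l\leq k\,.
\end{equation}

Let $\eta$ be a smooth function with values in $[0,1]$ that vanishes on $[0,1]$ and equals 1 on $[4,\infty)$. With $t_j:=\la^{-r_j}$, set
\[
\eta_j:=\eta\Big(\frac{|\tilde w|^2}{t_j^2\Theta^2}\Big)\,,\qquad h:=\frac1\la\sum_{j=1}^4\eta_j\,H(F_j,\tilde w)\,.
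\]
The tensor $H$ is linear in its first argument and homogeneous of degree $-1$ in the second, and $|\tilde w|\geq t_j\Theta$ on $\supp\eta_j$. Thus \eqref{sources}--\eqref{tame2} imply
\begin{equation}\label{hbound}
\|h\|_{C^k}\leq\sum_{j=1}^4\la^{C(1+r_j)-(N_j-N_{j-1})}\,.
\end{equation}

By~\eqref{H}, $\sum F_j-\la h\tilde w=\sum(1-\eta_j)F_j$. At any $x\in Z_j$, some index $\nu$ satisfies $\la^{-N_{j(\nu)}}|b_\nu(x)|\geq c\la^{-3}\Theta(x)$. Conditioning on the other variables, we get
\[
\mathbb P\big(|\tilde w(x)|\leq2t_j\Theta(x)\big)\leq C\la^3t_j\,.
\]
So the expectation of $\|(1-\eta_j)F_j\|^2$ is at most $\la^{C-2N_j-r_j}$. By Markov's inequality, there is a choice of the $\xi_\nu$ for which
\begin{equation}\label{resid}
\|\curl\tilde w-\la S\tilde w\|\leq\sum_{j=1}^4\la^{C-N_j-cr_j}\,.
\end{equation}

Fix $C$ and $c$ so that all the above estimates hold, and set
\[
N_j-N_{j-1}:=2C(1+r_j)+2k+15\,.
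\]
Then~\eqref{hbound} gives the required bound for $h$. The difference $N_4-N_j$ depends only on $r_{j+1},\dots,r_4$. We can therefore choose $r_4,r_3,r_2,r_1$, in this order, so that
\[
cr_j\geq C+P+1+N_4-N_j\,.
\]
The right side of~\eqref{resid} is then at most $\la^{-N_4-P}$.

Finally, let $w:=\la^{N_4}\tilde w$. The term $q$ dominates $\tilde w$ in $L^2$, so $\|w\|\geq1$. On a neighborhood $W_1$ of $K$ where $\chi_K=1$ and all the $b_\nu$ vanish, we have $w=b$ and $h=0$. This completes the proof.

\section{Proof of Theorem~\ref{T.neg}}\label{S.neg}

Here the sources will be absorbed by an exact eigenfield. A wave of unit size at a point has size $\la^{-1}$ at distance one. Removing it there costs a change of the metric of size $\la^{-2}$ oscillating at frequency $\la$, which is bounded but not small in $C^2$. We gain a factor $T^{-1/2}$ by removing the wave gradually, along geodesics of length $T$.

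\subsubsection*{Step 1: Normalization}
Let $w$ be an eigenfield with eigenvalue $\la$. By unique continuation, we can normalize it so that
\[
\min_{x\in M}\ \max_{\overline B(x,(R+1)/\la)}|w|=1\,.
\]
Let $p$ be a point where the minimum is attained. It suffices to prove the theorem along a subsequence of any given sequence of eigenvalues. So we may assume that $p\to p_\infty$, with convergent orthonormal frames.

By interior estimates, $w(\cdot/\la)$ is bounded in $C^m(B_R)$. Fix $A\geq1$ so large that this bound is less than $A\ep/4$. Fix also a smooth function $f$, compactly supported in an open hemisphere, such that $\Re\int f(\om)e_\om e^{i\om\cdot x}d\om$ is within $A\ep/4$ of $Av$ in $C^m(B_R)$. This is possible because the directions $\pm\om$ give the same real plane waves.

\subsubsection*{Step 2: Nonresonance}
Let $p_1,\dots,p_n$ be distinct points of the universal cover $\widetilde M$, with $n\geq2$, and let $d_i:=\dist(p_i,\cdot)$. We claim that, for any choice of signs,
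\begin{equation}\label{nonres}
\Big|\sum\pm\nabla d_i\Big|\neq1\qquad\text{almost everywhere.}
\end{equation}
Otherwise, by analyticity, equality holds on the complement of the $p_i$. Then $\Psi:=\sum_{i\geq2}\pm d_i$ satisfies $\pm2\partial_r\Psi+|\nabla\Psi|^2=0$ in polar coordinates at $p_1$. Letting $r\to0$ in opposite directions gives $\nabla\Psi(p_1)=0$. If the first nonconstant Taylor term of $\Psi$ had degree $j\geq2$, a nonzero term of order $r^{j-1}$ would be $O(r^{2j-2})$. So $\Psi$ is constant, which is absurd because it is singular at $p_2$.

Fix $T$ large. For $x\in M$, consider the geodesics from $p_\infty$ to $x$ with length in $[T/2,3T]$. By~\eqref{nonres}, the set $Z$ of points $x$ at which some signed sum of two or more of their unit tangents has length one is closed and null.

\subsubsection*{Step 3: A slowly absorbed wave}
Let $\tilde p$ be a lift of $p$, and let $b_\om$ be the normalized beam along $t\mapsto\exp_{\tilde p}(t\om)$ in $\widetilde M$. At $\tilde x=\exp_{\tilde p}(t\om_0)$ with $t\neq0$, the phase of $b_\om$ has a critical point at $\om=\om_0$, with value $t$. Its imaginary part is at least $c|\om-\om_0|^2$, since there are no conjugate points. For $F$ supported in our hemisphere, stationary phase gives, locally uniformly,
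\begin{equation}\label{sp}
\int F(\om,\tilde x)\,b_\om(\tilde x)\,d\om=\la^{-1}F(\om_0,\tilde x)\,\mathbf a(\tilde x)\,e^{i\la t}+O(\la^{-2})\,,
\end{equation}
where $i\nabla t\times\mathbf a=\mathbf a$. Each derivative of the error costs a factor $\la$.

When $F=F(\om)$, the left side $U$ of~\eqref{sp} satisfies $\Div(\overline U\times U)=\Oi$. Hence $\Div(|\mathbf a|^2\nabla t)=0$. It follows that $|\mathbf a|^2\leq C/\mathcal J$ for $|t|\geq1$, where $\mathcal J$ is the volume density in polar coordinates at $\tilde p$ and $C$ is independent of $T$.

The function $\log\mathcal J$ is uniformly Lipschitz for $|t|\geq1$. This is the usual bounded distortion estimate: geodesics from $\tilde p$ with nearby endpoints approach each other exponentially fast backwards, and so do the solutions of their Riccati equations. Comparing with an integral over disjoint balls, we get for every $x\in M$
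\begin{equation}\label{count}
\sum_{\substack{\tilde x\text{ over }x\\T\leq\dist(\tilde p,\tilde x)\leq2T}}\frac1{\mathcal J(\tilde x)}\leq CT\,.
\end{equation}

Take a smooth $\beta\geq0$, supported in $(1,2)$, with integral 1. Take a smooth $0\leq\zeta\leq1$ on $M$ that vanishes near $Z$ and equals 1 outside a set of very small measure. By Fubini's theorem, both integrals
\[
I_\pm(\om):=\int\beta(t/T)\,\zeta(\exp_p(\pm t\om))\,dt
\]
exceed $T/2$ for $\om$ in an open set of almost full measure, for all $p$ near $p_\infty$. Let $0\leq\vartheta\leq1$ be a cutoff supported in this set, with $\|(1-\vartheta)f\|_{L^1}$ as small as we wish. For $t\geq0$, define
\[
\chi_\om(\pm t):=1-\frac1{I_\pm(\om)}\int_0^t\beta(t'/T)\,\zeta(\exp_p(\pm t'\om))\,dt'\,.
\]
Let $w_1$ be the sum over deck transformations of $\Re\int\vartheta f\,\chi_\om b_\om\,d\om$, where $\chi_\om$ is evaluated at the Fermi coordinate along the beam.

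For large $\la$, the field $w_1(\cdot/\la)$ is within $A\ep/2$ of $Av$ in $C^m(B_R)$. Moreover, $|\nabla^lw_1|\leq C\la^l$ for $l\leq2$, and
\begin{equation}\label{small}
|w_1|\leq\tfrac15\qquad\text{outside }B(p,D/\la)\,,
\end{equation}
where $C$ and $D>R+1$ are independent of $T$. Indeed, by~\eqref{sp}, lifts at distance $d\geq d_0$ from $\tilde p$ contribute $O(\la^{-1})$. For $d\leq d_0$ with $d_0$ small, the phase is $d\,(\om\cdot\hat x+O(d))$. So $\int fb_\om\,d\om$ is small when $\la d$ is large, by an integration by parts away from two small caps around $\pm\hat x$.

Since $|\chi_\om'|\leq C/T$, equations~\eqref{sp} and~\eqref{count} give
\[
(\curl-\la)w_1=\la^{-1}\sum_j\Re(c_je^{i\la d_j})+O(\la^{-2})\,,\qquad\sum_j|c_j|^2\leq\theta^2:=C/T\,.
\]
Here $j$ runs over the lifts of $x$, the $d_j$ are their distances to $\tilde p$, and the $c_j$ are smooth and supported in $\supp\zeta$.

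We now use a Riesz product to turn this square-sum bound into a uniform one. In a global orthonormal frame, let $s_j$ be a fixed component of $\Re(c_je^{i\la d_j})$. Define the corresponding component of a field $G_0$ as
\[
\theta\,\Im\prod_j(1+is_j/\theta)\,.
\]
Then $|G_0|\leq C\theta$. The difference $G_0-\sum\Re(c_je^{i\la d_j})$ is a finite sum of terms $ae^{i\la\Psi}$, where $\Psi$ is a signed sum of at least three distinct $d_j$ and $\supp a\subset\supp\zeta$.

On $\supp a$ we have $|\nabla\Psi|\neq1$ by Step~2, so $i\nabla\Psi\times{}-1$ is invertible. Adding the fields $\la^{-2}(i\nabla\Psi\times{}-1)^{-1}ae^{i\la\Psi}$ to $w_1$, we obtain a real field $w_2=w_1+O(\la^{-2})$ with $(\curl-\la)w_2=\la^{-1}G_0+O(\la^{-2})$.

From now on we use the metric $\la^2g$, rescaling fields so that their lengths are unchanged. For large $\la$, the field $F:=(\curl-1)w_2$ satisfies
\begin{equation}\label{Fbound}
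\|F\|_{C^0}\leq C\la^{-2}T^{-1/2}\,,\qquad\|F\|_{C^l}\leq C_{l,T}\,\la^{-2}\,.
\end{equation}

\subsubsection*{Step 4: Moving the source to where $w$ is large}

\begin{lemma}\label{L.move}
For large $\la$, there are disjoint balls $E_i\subset M\setminus B(p,D)$ of radii $r_i\leq1$ and numbers $M_i\geq\max(1,C^{-1}r_i^{-L-2})$ such that, on $E_i$,
\[
|w|\geq M_i/2\,,\qquad|\nabla^lw|\leq CM_ir_i^{-l}\quad(l\leq2)\,.
\]
Moreover, every smooth $F$ can be written as $F=G-(\curl-1)Y$, with $G,Y$ smooth, $\supp G\subset\bigcup E_i$ and
\begin{gather*}
\|G\|_{C^2(E_i)}\leq Cr_i^{-L}\|F\|_{C^0}\,,\qquad\|Y\|_{C^2(E_i)}\leq Cr_i^{-L}\|F\|_{C^3}\,,\\
\|Y\|_{C^m(B(p,R))}\leq C\|F\|_{C^{m+1}}\,.
\end{gather*}
The constants $C$ and $L$ depend only on $g$, $D$ and $m$.
\end{lemma}

\begin{proof}
Take a maximal $10D$-separated set containing $p$, and discard $p$. Within distance $R+1$ of each remaining point there is a point $z_i$ with $|w(z_i)|\geq1$. Let $y_i$ maximize $(1-\dist(x,z_i))^{L+2}|w(x)|$ on $\overline B(z_i,1)$. Put $M_i:=|w(y_i)|$ and $2\rho_i:=1-\dist(y_i,z_i)$. Then $M_i\geq(2\rho_i)^{-L-2}$, and $|w|\leq2^{L+2}M_i$ on $B(y_i,\rho_i)$. By interior estimates, the first assertion holds for $E_i:=B(y_i,r_i)$ with $r_i:=c\rho_i$ and $c$ small.

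Write $F=\sum F_i$ using a partition of unity subordinate to the balls $B(y_i,50D)$. Fix $D'\gg D$ such that 1 is not a Dirichlet eigenvalue of the Euclidean ball of radius $D'$. On $B(y_i,D')$, the operator
\[
\Gamma_i:=(\curl+1+\nabla\Div)(\Delta-1)^{-1}\,,
\]
with Dirichlet conditions, is a right inverse of $\curl-1$. Work in normal coordinates at $y_i$. For $D'/3\leq|x|\leq D'/2$ and $|y|\leq50D$, its kernel converges smoothly to the Euclidean one as $\la\to\infty$. The limit solves the Helmholtz equation in $y$ for $|y|<D'/3$. So its Taylor series at $y=0$ converges uniformly for $|y|\leq50D$.

Let $\varphi_i$ be a mollifier supported in $E_i$, and let $\chi$ be a cutoff with $\nabla\chi$ supported in the above shell. Set
\[
G_i:=\sum_{|\alpha|\leq n}\frac{(-\partial)^\alpha\varphi_i}{\alpha!}\int y^\alpha F_i\,dy\,,\qquad Y_i:=\chi\,\Gamma_i(G_i-F_i)\,.
\]
Then $F=\sum G_i-(\curl-1)\sum Y_i+F'$, where $F':=\sum\nabla\chi\times\Gamma_i(G_i-F_i)$.

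The balls $B(y_i,D')$ have bounded overlap. Choose first $n$ large, then $L:=n+6$, then $c$ small, and finally $\la$ large. The Taylor expansion of the kernel gives $\|F'\|_{C^0}\leq\frac12\|F\|_{C^0}$. Since the kernel is smooth off the diagonal, we also have $\|F'\|_{C^l}\leq C_l\|F\|_{C^0}$.

The stated bounds hold for $\sum G_i$ and $\sum Y_i$ by Schauder estimates. Away from $y_i$ we use that $G_i$ is bounded, independently of $r_i$, as a distribution of order $n$. Repeating the construction with $F'$ and summing the resulting geometric series proves the lemma.
\end{proof}

Apply the lemma to the field $F$ in~\eqref{Fbound}, and put $u:=w+w_2+Y$. Then $\curl u=u+G$. By~\eqref{small} and~\eqref{Fbound}, for large $\la$ we have $|u|\geq M_i/4$ and $|\nabla^lu|\leq CM_ir_i^{-l}$ on $E_i$, for $l\leq2$.

Hence $h:=H(G,u)$ is smooth, $\curl u=(I+h)u$, and
\[
\|h\|_{C^2}\leq C\sup_i\frac{r_i^{-L-2}}{M_i}\,\|F\|_{C^0}\leq C\la^{-2}T^{-1/2}\,.
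\]
In the original metric this says that $\|h\|_{C^2}\leq CT^{-1/2}$, with $C$ independent of $T$. For $T$ large, the metric $g':=g_{I+h}$ is therefore $\ep$-close to $g$ in $C^2$. It equals $g$ on $B(p,R/\la)$, and the Beltrami field corresponding to $u/A$ reproduces $v$ at $p$. The theorem follows.

\section{Concluding remarks}\label{S.final}

\subsubsection*{The set $\cE$ is large on every manifold}
Any metric has a closed geodesic, which we may take to be simple after a small perturbation. Apply perturbation (b) of Section~\ref{S.net} along it, with $E$ arbitrary and a cutoff at radius $r$. This changes the metric by $O(r^{1-\alpha})$ in $C^{1,\alpha}$.

If the normal holonomy is $\pm I$, make the Jacobi operator equal to $\operatorname{diag}(a_1^2,a_2^2)$. Otherwise make it equal to $a_1^2I$. For generic $a_1,a_2$ the geodesic becomes elliptic. Thus $\cE$ is $C^{1,\alpha}$-dense. For the round sphere and for flat tori, $E$ can be taken small with $r$ fixed, so these metrics lie in the $C^\infty$ closure of $\cR$.

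\subsubsection*{Pinched spheres}
Ballmann, Thorbergsson and Ziller~\cite{BTZ} proved that a metric on the sphere with sectional curvatures in $[\frac9{16},1]$ has a closed geodesic whose multipliers all have modulus one. For a generic metric these multipliers are distinct~\cite{KT}. Theorems~\ref{T.main} and~\ref{T.local} therefore hold for a $C^\infty$-generic metric on the 3-sphere with curvatures in $(\frac9{16},1)$.

\subsubsection*{The result cannot hold for all metrics}
Take a flat torus whose dual lattice contains no two vectors of equal length other than opposite ones. Every Beltrami field is then a single plane wave. Its vortex lines are straight, so none of them is a contractible closed curve.

\subsubsection*{What remains open}
We expect Theorem~\ref{T.main} to hold for a $C^\infty$-generic metric without any assumption on its geodesics. Our proof does not give this, since it needs an approximate eigenfield of infinite order that is negligible near the link. In negative curvature we have obtained only $C^2$ density, and only for links contained in a ball.

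\end{document}
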